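\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}

\title[Minimizing polyharmonic maps]{Partial regularity of minimizing polyharmonic maps into arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polyharmonic map, singular set, Luckhaus lemma, monotonicity formula, tangent map, finite fundamental group}
\subjclass[2020]{58E20, 35J48, 49N60}

\begin{document}

\begin{abstract}
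We consider maps from an open subset of $\R^n$ into a closed manifold that locally minimize $\int|D^ku|^2$, with $n>2k$. We prove that, for every order, dimension and target, such a map is smooth outside a closed $\Hs^{n-2k}$-null set, and that sequences with bounded energy subconverge strongly to minimizers. We determine the largest dimension $n_k$ up to which tangent maps are always homogeneous: $n_1=n_2=\infty$, $n_3=30$, and $2k+4\le n_k<\infty$ for $k\ge3$. If $n\le n_k$, the singular set has dimension at most $n-2k-1$. If $n>n_k$, a logarithmic spiral is a minimizer. When the universal covering of the target is compact and $(2k-1)$-connected, we also obtain a universal energy bound and show that the singular set has dimension less than $n-2k$ for every $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be open, let $\N\subset\R^\nu$ be a compact connected smooth submanifold without boundary, and let $k\ge1$ be an integer. We study the energy
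\[
E(u,K)=\int_K|D^ku|^2\,dx
\]
on maps with values in $\N$. A map $u\in W^{k,2}_{\loc}(\Omega,\N)$ is a \emph{minimizing polyharmonic map}, or a \emph{$k$-minimizer}, if $E(u,K)\le E(v,K)$ whenever $v\in W^{k,2}_{\loc}(\Omega,\N)$ agrees with $u$ outside a compact set $K\subset\Omega$. The direct method provides one for every boundary datum that has an extension of finite energy. The basic question concerns the size of $\sing u$, the complement in $\Omega$ of the largest open set on which $u$ is smooth.

When $n=2k$ this set is empty, even for weak solutions of the Euler--Lagrange equation, by a theorem of Gastel and Scheven \cite{GS}. We assume from now on that $n>2k$.

When $k=1$, Schoen and Uhlenbeck \cite{SU} proved that $\sing u$ has Hausdorff dimension at most $n-3$, and Luckhaus \cite{Lu} proved that limits of minimizers are minimizers. When $k=2$, partial regularity is due to Chang, Wang and Yang \cite{CWY} for spheres and to C.~Wang \cite{Wa} for general targets. The bound $n-5$ for minimizers was obtained by Hong and Wang \cite{HW} for spheres and by Scheven \cite{Sc} for general targets. These dimension bounds all depend on a monotonicity formula.

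When $k\ge3$, no such formula has been available in general. Blatt \cite{Bl} found one for $k=3$ in a bounded range of dimensions. Angelsberg and Pumberger \cite{AP} proved a regularity criterion under an additional integrability assumption. The result closest to ours is that of Gastel \cite{Ga}, who showed that $\Hs^{n-2k}(\sing u)=0$ for $k$-minimizers provided that
\[
\pi_1(\N)\simeq\dots\simeq\pi_{2k-1}(\N)\simeq\{0\}.
\]
This hypothesis excludes the spheres $\mathbb S^m$ with $m<2k$, and every target that is not simply connected. To our knowledge, partial regularity for general targets has remained open.

We settle this problem. Write $Q_r(x)=x+(-r,r)^n$ and
\[
\Phi(u,x,r)=\sum_{j=1}^kr^{2j-n}\int_{Q_r(x)}|D^ju|^2 .
\]

\begin{theorem}\label{thm1}
For every $k\ge1$, $n>2k$ and $\N$, the following assertions hold.
\begin{enumerate}
\item There is $\varepsilon_0=\varepsilon_0(n,k,\N)>0$ such that a $k$-minimizer $u$ in $\Omega$ is smooth in $Q_r(x)$ whenever $Q_{2r}(x)\Subset\Omega$ and $\Phi(u,x,2r)\le\varepsilon_0$.
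\item Every $k$-minimizer $u$ satisfies $\Hs^{n-2k}(\sing u)=0$.
\item If $(u_i)$ is a sequence of $k$-minimizers in $\Omega$ with locally bounded energy, then a subsequence converges strongly in $W^{k,2}_{\loc}(\Omega)$ to a $k$-minimizer $u$. Along this subsequence, if $x_i\in\sing u_i$ and $x_i\to x\in\Omega$, then $x\in\sing u$.
\end{enumerate}
\end{theorem}

Our strategy comes from the $\eta$-compactness argument of Bulanyi, Van Schaftingen and Van Vaerenbergh \cite[Section~3]{BVV} for $p$-harmonic maps. That argument builds on \cite{Ca,HKL,Lu}; see \cite{CFW} for related work on Ginzburg--Landau functionals. A minimizer is compared with a map built on a grid selected by averaging. Small energy removes the topological obstructions on the low-dimensional cells, and the other cells are filled by homogeneous extension. The point we exploit is that this comparison improves the energy bound \emph{without any monotonicity formula}.

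Two difficulties appear when $k\ge2$. First, maps defined cell by cell do not belong to $W^{k,2}$. We use instead a single map which collapses a neighborhood of the interface onto a skeleton, and which is smooth off a set of codimension $2k+1$. We average over its translations, as in the opening technique of \cite{BL,BPVS}. Second, a reparametrization at scale $\lambda$ creates terms of size $\lambda^{2-2k}|Du|^2$, which are too large for a compactness argument. We therefore collapse only the part of the interface where the energy concentrates.

To go further we need to know when tangent maps are homogeneous. By a \emph{tangent map} of $u$ at $x_0$ we mean a limit in $W^{k,2}_{\loc}(\R^n)$ of $u(x_0+r_i\,\cdot)$ with $r_i\to0$. Define
\begin{equation}\label{alpha}
\alpha_{n,k}(\xi)=\sum_{j=0}^{k-1}\int_{2j}^{2j+n-2k}\frac{\xi\,ds}{s^2+\xi^2},
\qquad
n_k=\sup\{n>2k:\ \alpha_{n,k}(\xi)<\pi\text{ for all }\xi>0\}.
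\end{equation}
By Lemma~\ref{lem:nk}, $n_1=n_2=\infty$, $n_3=30$, and $2k+4\le n_k<\infty$ for all $k\ge3$.

\begin{theorem}\label{thm2}
For every $k\ge1$ and $n>2k$, the following assertions hold.
\begin{enumerate}
\item If $n\le n_k$, then a $k$-minimizer has tangent maps at every point, and all of them are $k$-minimizers that are homogeneous of degree $0$.
\item If $n\le n_k$, then every $k$-minimizer $u$ satisfies $\dim_{\Hs}\sing u\le n-2k-1$. If $n=2k+1$, then $\sing u$ is locally finite.
\item If $n>n_k$, there is $\xi>0$ such that
\[
u(x)=\bigl(\cos(\xi\log|x|),\,\sin(\xi\log|x|),\,0,\dots,0\bigr)
\]
is a $k$-minimizer from $\R^n$ into $\mathbb S^m$ for every $m\ge1$. Its tangent maps at $0$ form a circle, and none of them is homogeneous.
\end{enumerate}
\end{theorem}

Assertion (ii) extends the theorems of Schoen--Uhlenbeck and Scheven to every order, in the range $n\le n_k$. Assertion (iii) shows that beyond this range no monotonicity formula can force homogeneity.

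The second ingredient of \cite{BVV}, lifting to a compact universal covering, still gives information when $n>n_k$.

\begin{theorem}\label{thm3}
If $\pi_1(\N)$ is finite and $\pi_j(\N)\simeq\{0\}$ for $2\le j\le2k-1$, then there are $C,\delta>0$, depending only on $n$, $k$ and $\N$, such that every $k$-minimizer $u$ in $\Omega$ satisfies the following assertions.
\begin{enumerate}
\item $E(u,Q_r(x))\le Cr^{n-2k}$ whenever $Q_{2r}(x)\Subset\Omega$.
\item $\dim_{\Hs}\sing u\le n-2k-\delta$.
\end{enumerate}
\end{theorem}

This applies to $\mathbb{RP}^m$ and to all other spherical space forms of dimension $m\ge2k$. Once the map has been lifted, the comparison maps are of the type used in \cite{HL,HKL,Ga}.

All our results are interior. We do not know whether the bound $n-2k-1$ persists when $n>n_k$.

\section{Preliminaries}

\subsection{Conventions and notation}
We put $d=n-2k\ge1$. Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $n$, $k$ and $\N$. We write $B_r(x)$ for Euclidean balls, and we omit the center of a ball or cube when it is the origin. The function $\dist$ refers to the norm $|\cdot|_\infty$, and $[A]_t=\{x:\dist(x,A)\le t\}$, with $[\emptyset]_t=\emptyset$. The quantity $|D^ju|^2$ is the sum of $|\partial_{i_1}\cdots\partial_{i_j}u|^2$ over all $j$-tuples of indices, and
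\[
e(u)=\sum_{j=1}^k|D^ju|^{2k/j}.
\]

\subsection{Nearest point retraction and interpolation inequalities}
Fix $\delta_\N>0$ and $\Pi\in C_c^\infty(\R^\nu,\R^\nu)$ which agrees with the nearest point retraction onto $\N$ up to Euclidean distance $\delta_\N$ from $\N$. For $y\in\N$, the map $D\Pi(y)$ is the orthogonal projection onto $T_y\N$.

If $F$ is smooth with bounded derivatives and $f\in W^{k,2}\cap L^\infty$, then $F\circ f\in W^{k,2}_{\loc}$, and the chain rule gives
\begin{equation}\label{chain}
e(F\circ f)\le C_F\,e(f).
\end{equation}
Let $u\in W^{k,2}(Q_r(x),\N)$. Since $u$ is bounded, the Gagliardo--Nirenberg inequalities \cite{Ni} and the inequalities of Poincar\'e and H\"older yield
\begin{gather}
r^{-d}\int_{Q_r(x)}e(u)\le C\Phi(u,x,r),\qquad
\Phi(u,x,r)\le C\sum_{j=1}^k\Bigl(r^{-d}\int_{Q_r(x)}e(u)\Bigr)^{j/k},\label{GN}\\
r^{2j-n}\int_{Q_r(x)}|D^ju|^2\le C\bigl(1+r^{-d}E(u,Q_r(x))\bigr)^{j/k}\qquad(1\le j\le k).\label{interp}
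\end{gather}
Inequality \eqref{interp} also holds on balls. We recall that relatively closed $\Hs^{n-1}$-null sets are removable for $W^{k,2}$.

\subsection{Minimizing polyharmonic maps}
Let $u$ be a $k$-minimizer. The competitors $\Pi(u+s\varphi)$ give
\begin{equation}\label{EL}
\int_\Omega D^ku\cdot D^k\bigl(D\Pi(u)\varphi\bigr)=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega,\R^\nu).
\end{equation}
We use the following regularity theorem, which is classical for $k=1$.

\begin{theorem}[Gastel and Scheven \cite{GS}]\label{thm:GS}
If $n\ge2k$, every H\"older continuous solution $u\in W^{k,2}_{\loc}(\Omega,\N)$ of \eqref{EL} is smooth.
\end{theorem}

For $X\in C_c^\infty(\Omega,\R^n)$, let $\mathcal Q_X(f)$ be the derivative at $s=0$ of the energy of $f\circ(\mathrm{id}+sX)$. A change of variables shows that $\mathcal Q_X$ is a continuous quadratic form on $W^{k,2}_{\loc}(\Omega,\R^\nu)$. For smooth $f$,
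\begin{equation}\label{Qsmooth}
\mathcal Q_X(f)=2\int D^kf\cdot D^k(X\cdot\nabla f)=2\int(X\cdot\nabla f)\cdot(-\Delta)^kf .
\end{equation}
By the Leibniz rule and density, every $f\in W^{k,2}_{\loc}$ satisfies
\begin{equation}\label{Qweak}
\begin{gathered}
\mathcal Q_X(f)=\int\Bigl(2k\sum_{i,j}\partial_iX_j\,\partial_iD^{k-1}f\cdot\partial_jD^{k-1}f-|D^kf|^2\operatorname{div}X\Bigr)+\mathcal R,\\
|\mathcal R|\le C\sum_{j=1}^{k-1}\int|D^{k+1-j}X|\,|D^jf|\,|D^kf|.
\end{gathered}
\end{equation}
For a $k$-minimizer $u$ we have $\mathcal Q_X(u)=0$.

\section{Extension from a cubical grid}

\subsection{Collapsing onto a skeleton}
Let $K_\ell\subset\R^n$ be the set of points with at most $\ell$ coordinates outside $\Z$. This is the $\ell$-skeleton of the unit grid. Let $X_\ell$ be the set of points with at least $\ell$ coordinates in $\frac12+\Z$.

\begin{lemma}\label{lem:collapse}
Let $V$ be a nonempty finite union of closed cubes of the unit grid. Let $S$ be either $X_{2k+1}$ or $\partial V\cap X_{2k}$, and let $\rho=\min\{1,\dist(\cdot,S)\}$. There are smooth maps $\Psi:\R^n\setminus S\to\R^n$ and $\chi:\R^n\setminus S\to[0,1]$ with the following properties.
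\begin{enumerate}
\item $|\Psi(y)-y|_\infty\le1$, and $\chi=\mathbf 1_V$ outside $[\partial V]_1$.
\item $|D^j\Psi|+|D^j\chi|\le C\rho^{-j}$ for $1\le j\le k$, and $\int_Q\rho^{-2k}\le C$ for every unit cube $Q$.
\item If $S=X_{2k+1}$, then $\Psi$ takes its values in $K_{2k}$.
\item If $S=\partial V\cap X_{2k}$, then $\Psi(y)\in K_{2k-1}$ whenever $0<\chi(y)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The regularized distance \cite[Chapter~VI, \S2]{St} provides $\sigma\in C^\infty(\R^n\setminus S)$ with $c\rho\le\sigma\le\rho/8$ and $|D^j\sigma|\le C\rho^{1-j}$. Let $\kappa\ge0$ be a mollifier supported in $Q_1$, and let $q(y)$ be the point of $\Z^n$ nearest to $y$. Define
\[
\Psi(y)=\int q(y-\sigma(y)z)\kappa(z)\,dz,\qquad
\chi(y)=\int\mathbf 1_V(y-\sigma(y)z)\kappa(z)\,dz .
\]
Property (i) is immediate. If $F$ has bounded oscillation on unit cubes, the derivatives of order $m\ge1$ of $(y,s)\mapsto\int F(y-sz)\kappa(z)\,dz$ are $O(s^{-m})$ for $s\le1$. The chain rule then gives the derivative bounds in (ii). Near any unit cube, $S$ lies in a bounded number of affine subspaces of codimension $2k+1$, which gives the integral bound.

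The $i$-th coordinate of $\Psi(y)$ is an integer unless $y_i$ is within $\sigma(y)$ of $\frac12+\Z$. Since $\sigma<\dist(\cdot,S)$, this proves (iii).

For (iv), suppose that $0<\chi(y)<1$ and $\Psi(y)\notin K_{2k-1}$. There is a point $y'$ in a closed $(n-1)$-face $F\subset\partial V$ with $|y-y'|_\infty\le\sigma(y)$. There is also a set $I$ of $2k$ indices such that $y_i$ is within $\sigma(y)$ of a half-integer $h_i$ for each $i\in I$. For such $i$ we have $|y'_i-h_i|\le1/4$, so the face $F$ extends in the direction $i$ over $[h_i-\frac12,h_i+\frac12]$. Replacing $y'_i$ by $h_i$ for all $i\in I$ gives a point of $S$ within $\sigma(y)$ of $y$. This is impossible.
\end{proof}

\subsection{Gluing two maps}
The next proposition is a Luckhaus lemma of order $k$. The set $Z$ is the part of the interface near which the two maps are not known to be uniformly close.

\begin{prop}\label{prop:glue}
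For each $\lambda>0$ there is $\eta=\eta(\lambda,n,k,\N)>0$ with the following property. Let $V$ be a nonempty finite union of closed cubes of the grid $\lambda\Z^n$ with $[V]_{10\lambda}\subset\Omega$. Put $W=\partial V$ and $A=[W]_{10\lambda}$, and let $Z\subset W$ be closed. Assume that $u,v\in W^{k,2}_{\loc}(\Omega,\N)$ satisfy
\begin{equation}\label{gluehyp}
\|u-v\|_{W^{k,2}(A)}^{2k-1}\|u-v\|_{L^2(A)}\le\eta,
\qquad
|u-v|\le\delta_\N\ \text{ a.e.\ in }[W]_{3\lambda}\setminus[Z]_{3\lambda}.
\end{equation}
Then there is $w\in W^{k,2}_{\loc}(\Omega,\N)$ such that $w=v$ in $V\setminus[W]_{7\lambda}$, $w=u$ outside $[V]_{7\lambda}$, and
\begin{equation}\label{glueest}
\begin{split}
E(w,[W]_{7\lambda})\le{}&C\int_A\Bigl(e(u)+e(v)+\sum_{j=0}^{k-1}\lambda^{2j-2k}|D^j(u-v)|^2\Bigr)\\
&+C\sum_{j=1}^{k-1}\lambda^{2j-2k}\int_{[Z]_{10\lambda}}\bigl(|D^ju|^2+|D^jv|^2\bigr).
\end{split}
\end{equation}
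The constant $C$ does not depend on $\lambda$, $V$ or $Z$.
\end{prop}

\begin{proof}
By scaling we may take $\lambda=1$. Apply Lemma~\ref{lem:collapse} with $S=W\cap X_{2k}$. Choose a smooth $\zeta:\R^n\to[0,1]$, equal to $1$ on $[Z]_5$ and to $0$ outside $[Z]_6$, whose derivatives up to order $k$ are bounded by $C$. For $b\in[0,1]^n$ define
\[
T_b(y)=b+y+\zeta(y)(\Psi(y)-y),\qquad
f_b(b+y)=(1-\chi(y))\,u(T_b(y))+\chi(y)\,v(T_b(y)).
\]
Then $|T_b(y)-y|_\infty\le2$ and $|D^jT_b|\le C\rho^{-j}$. Moreover, $f_b=v$ in $V\setminus[W]_7$ and $f_b=u$ outside $[V]_7$.

\emph{Step 1: averaging.} For Borel $g\ge0$ and Borel $G\subset\R^n$, Fubini's theorem and Lemma~\ref{lem:collapse}~(ii) give
\begin{equation}\label{avg}
\int_{[0,1]^n}\int_G\rho(y)^{-2k}g(T_b(y))\,dy\,db
\le\int_G\rho(y)^{-2k}\int_{Q_2(y)}g(z)\,dz\,dy\le C\int_{[G]_2}g .
\end{equation}
In particular, the preimage under $T_b$ of a given null set is null for a.e.\ $b$.

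Choose smooth $\R^\nu$-valued maps $u_m$, $v_m$ converging to $u$, $v$ in $W^{k,2}$ near $A$, with summable errors. By \eqref{avg}, for a.e.\ $b$ the maps $(D^ju_m)\circ T_b$ converge to $(D^ju)\circ T_b$ in $L^2([W]_8)$ and a.e., for $0\le j\le k$. The same is true for $v$. Hence, for a.e.\ $b$, the maps $u\circ T_b$ and $v\circ T_b$ take values in $\N$, belong to $W^{k,2}_{\loc}$ off $S$, and obey the chain rule.

\emph{Step 2: the energy.} Let $1\le j\le k$. If $y\in[Z]_6$, then
\[
|D^jf_b|(b+y)\le C\rho(y)^{-j}\Bigl(|u-v|+\sum_{i=1}^j(|D^iu|+|D^iv|)\Bigr)(T_b(y)).
\]
If $y\notin[Z]_6$, then $T_b$ is a translation near $y$, and
\[
|D^jf_b|(b+y)\le C\rho(y)^{-j}\Bigl(|D^ju|+|D^jv|+\sum_{i=0}^{j-1}|D^i(u-v)|\Bigr)(T_b(y)).
\]
We raise these bounds to the power $2k/j$. We use the boundedness of $u-v$ and the inequality $s^{2k/j}\le s^2+s^{2k/i}$, valid for $s\ge0$ and $1\le i\le j\le k$. The result is
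\[
e(f_b)(b+y)\le C\rho(y)^{-2k}\bigl(g_1(T_b(y))+\mathbf 1_{[Z]_6}(y)\,g_2(T_b(y))\bigr),
\]
where $g_1$ and $g_2$ are the integrands in the first and second lines of \eqref{glueest}. By \eqref{avg}, the mean over $b$ of $\int_{[W]_7}e(f_b)$ is bounded by the right-hand side of \eqref{glueest}. Since $S$ is removable, $f_b\in W^{k,2}_{\loc}(\Omega,\R^\nu)$ for a.e.\ $b$.

\emph{Step 3: the distance to $\N$.} Where $\chi(y)\in\{0,1\}$ we have $f_b(b+y)\in\N$. Elsewhere $y\in[W]_1$, and $f_b(b+y)$ is within $|u-v|(T_b(y))$ of $\N$. If also $\zeta(y)<1$, then $T_b(y)\in[W]_3\setminus[Z]_3$, and this quantity is at most $\delta_\N$ by \eqref{gluehyp}.

It remains to bound the essential supremum $M(b)$ of $|u-v|\circ T_b$ on $\{0<\chi<1,\ \zeta=1\}$. By Lemma~\ref{lem:collapse}~(iv), $T_b$ maps this set into the union of the sets $b+F$, where $F$ ranges over the $(2k-1)$-faces of the grid contained in $[W]_3$. On a unit cube of dimension $2k-1$, smooth maps satisfy
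\[
\|\varphi\|_{L^\infty}^2\le C\|\varphi\|_{W^{k,2}}^{2-1/k}\|\varphi\|_{L^2}^{1/k}.
\]
Apply this to $u_m-v_m$ on each $b+F$, sum over $F$, and integrate in $b$. H\"older's inequality, Fubini's theorem and Fatou's lemma give
\[
\int_{[0,1]^n}M(b)^2\,db\le C\|u-v\|_{W^{k,2}(A)}^{2-1/k}\|u-v\|_{L^2(A)}^{1/k}\le C\eta^{1/k}.
\]
If $\eta$ is small, there is therefore $b$ such that $M(b)\le\delta_\N$ and $\int_{[W]_7}e(f_b)$ is at most three times its mean. By \eqref{chain}, the map $w=\Pi\circ f_b$ has the required properties.
\end{proof}

\subsection{Minimizers with small energy}
In the next two lemmas $u$ is a $k$-minimizer in a neighborhood of $\overline{Q_r(x)}$, and $\bar u$ is its mean over $Q_r(x)$.

\begin{lemma}\label{lem:cacc}
There is $\varepsilon_1>0$ such that $\Phi(u,x,r)\le\varepsilon_1$ implies
\[
\Phi(u,x,r/2)\le\tfrac18\Phi(u,x,r)+Cr^{-n}\int_{Q_r(x)}|u-\bar u|^2 .
\]
\end{lemma}

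\begin{proof}
Take $x=0$ and $r=1$, and write $\Phi=\Phi(u,0,1)$. Let $p\in\N$ be a point nearest to $\bar u$. Then, on $Q_1$,
\begin{equation}\label{nearest}
\|u-p\|_{L^2}\le2\|u-\bar u\|_{L^2},\qquad\|u-p\|_{W^{k,2}}^2\le C\Phi .
\end{equation}
Let $M\ge1$ be an integer and $\lambda=1/(80M)$. The shells $[\partial Q_s]_{10\lambda}$, for $s=\frac12+(20m-10)\lambda$ and $m=1,\dots,M$, have disjoint interiors. By \eqref{GN}, one of them, say $A$, satisfies $\int_Ae(u)\le C\Phi/M$.

Apply Proposition~\ref{prop:glue} with $V=\overline{Q_s}$, $Z=W$ and $v=p$. The second condition in \eqref{gluehyp} is void. The first holds by \eqref{nearest} if $\varepsilon_1$ is small in terms of $M$. Minimality gives
\[
E(u,Q_{1/2})\le E(w,[W]_{7\lambda})\le\frac CM\Phi+C_M\|u-p\|_{W^{k-1,2}(Q_1)}^2 .
\]
The same bound follows for $\Phi(u,0,1/2)$. Fix $M$ so that the first term in that bound is at most $\Phi/16$. We conclude with \eqref{nearest} and the inequality $\|f\|^2_{W^{k-1,2}}\le\gamma\|f\|^2_{W^{k,2}}+C_\gamma\|f\|^2_{L^2}$, for small $\gamma>0$.
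\end{proof}

\begin{lemma}\label{lem:decay}
There are $\tau\in(0,1)$ and $\varepsilon_2>0$ such that $\Phi(u,x,r)\le\varepsilon_2$ implies $\Phi(u,x,\tau r)\le\tau\Phi(u,x,r)$.
\end{lemma}

\begin{proof}
Let $\tau=2^{-m}$, with $m$ to be fixed. If no $\varepsilon_2$ works, there are minimizers $u_i$ with $\Phi(u_i,0,1)=\omega_i^2\to0$ and $\Phi(u_i,0,\tau)>\tau\omega_i^2$. Choose $p_i\in\N$ as in \eqref{nearest}. Along a subsequence, $p_i\to p$, and $v_i=(u_i-p_i)/\omega_i$ converges weakly in $W^{k,2}(Q_1)$ and strongly in $L^2(Q_1)$ to a map $v$ with $\|v\|_{W^{k,2}}\le C$.

The component of $u_i-p_i$ normal to $\N$ at $p_i$ is $O(|u_i-p_i|^2)$, so $v$ takes its values in $T_p\N$. By \eqref{chain} and \eqref{GN}, $D\Pi(u_i)\to D\Pi(p)$ in $W^{k,2}(Q_1)$. Dividing \eqref{EL} by $\omega_i$ and passing to the limit, we obtain $\Delta^kv=0$. Interior estimates give $s^{-n}\int_{Q_s}|v-\bar v_s|^2\le Cs^2$ for $0<s\le1$, where $\bar v_s$ is the mean of $v$ over $Q_s$.

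For large $i$, Lemma~\ref{lem:cacc} applies to $u_i$ at the scales $1,2^{-1},\dots,2^{-m}$. Thus the numbers $a_l=\limsup_i\omega_i^{-2}\Phi(u_i,0,2^{-l})$ satisfy $a_0=1$ and $a_{l+1}\le a_l/8+C4^{-l}$. Hence $\tau\le a_m\le C'\tau^2$, with $C'$ independent of $m$. This is a contradiction if $m$ is large.
\end{proof}

\begin{prop}\label{prop:eps}
There is $\varepsilon_0>0$ such that, if $u$ is a $k$-minimizer in $\Omega$, $Q_{2r}(x)\Subset\Omega$ and $\Phi(u,x,2r)\le\varepsilon_0$, then $u$ is smooth in $Q_r(x)$ and
\[
|u(y)-u(z)|\le C(|y-z|/r)^{1/2}\qquad\text{for }y,z\in Q_r(x).
\]
There is $\varepsilon_*>0$ such that $\int_{Q_{2r}(x)}e(u)<\varepsilon_*(2r)^d$ implies $\Phi(u,x,2r)\le\varepsilon_0$.
\end{prop}

\begin{proof}
Take $\varepsilon_0=2^{-n}\varepsilon_2$. Then $\Phi(u,y,r)\le\varepsilon_2$ for every $y\in Q_r(x)$. Iterating Lemma~\ref{lem:decay} gives $\Phi(u,y,s)\le Cs/r$ for $s\le r$. Morrey's lemma yields the H\"older estimate, and Theorem~\ref{thm:GS} yields smoothness. The last statement follows from \eqref{GN}.
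\end{proof}

\section{Convergence to a minimizing polyharmonic map}

\subsection{Strong compactness}

\begin{prop}\label{prop:comp}
A sequence $(u_i)$ of $k$-minimizers in $\Omega$ with locally bounded energy has a subsequence that converges strongly in $W^{k,2}_{\loc}(\Omega)$ to a $k$-minimizer.
\end{prop}

\begin{proof}
By \eqref{GN} and \eqref{interp}, we may assume that $u_i\to u$ weakly in $W^{k,2}_{\loc}$, strongly in $W^{k-1,2}_{\loc}$ and a.e. We may also assume that $(e(u_i)+e(u))\,dx$ converges weakly$^*$ to a Radon measure $\mu$.

Let $v\in W^{k,2}_{\loc}(\Omega,\N)$ agree with $u$ outside a compact set $K$. Choose a nonempty open set $U$ with $K\subset U\Subset\Omega$ and $\mu(\partial U)=0$. It suffices to prove that
\begin{equation}\label{goal}
\limsup_{i\to\infty}E(u_i,U)\le E(v,U).
\end{equation}
Indeed, lower semicontinuity then shows that $u$ is a minimizer, and the choice $v=u$ gives strong convergence in $U$.

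Take $\lambda>0$ so small that $[\partial U]_{21\lambda}\subset\Omega\setminus K$. Let $V$ be the union of the closed cubes of the grid $\lambda\Z^n$ that meet $U$. Both $W=\partial V$ and $V\setminus U$ lie in $[\partial U]_\lambda$. Define the closed set
\[
Z=\bigl\{x\in W:\ \mu\bigl(\overline{Q_{20\lambda}(x)}\bigr)\ge\varepsilon_*(20\lambda)^d\bigr\}.
\]
Choosing a maximal disjoint family of cubes $\overline{Q_{20\lambda}(x)}$ with $x\in Z$, we see that
\begin{equation}\label{volZ}
\bigl|[Z]_{10\lambda}\bigr|\le C\lambda^{2k}\mu([W]_{20\lambda}).
\end{equation}

If $x\in W\setminus Z$, then Proposition~\ref{prop:eps} applies to $u_i$ on $Q_{20\lambda}(x)$ for large $i$, so $u_i\to u$ uniformly on $Q_{10\lambda}(x)$. The cubes of this form centered at a maximal $\lambda$-separated subset of $W\setminus Z$ are finite in number and cover $[W]_{3\lambda}\setminus[Z]_{3\lambda}$. Since $v=u$ on $[W]_{10\lambda}$, the pair $(u_i,v)$ satisfies both conditions in \eqref{gluehyp} for large $i$. Let $w_i$ be the map given by Proposition~\ref{prop:glue}.

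In \eqref{glueest}, the terms containing $u_i-v$ tend to $0$. For the terms in its second line we use \eqref{volZ} and
\[
\lambda^{2j-2k}|D^jf|^2\le\lambda^{-2k}+|D^jf|^{2k/j}.
\]
This gives $\limsup_iE(w_i,[W]_{7\lambda})\le C\mu([W]_{20\lambda})$. By the minimality of $u_i$,
\[
E(u_i,U)\le E(w_i,[V]_{7\lambda})\le E(v,U)+E(u,V\setminus U)+E(w_i,[W]_{7\lambda}).
\]
Hence $\limsup_iE(u_i,U)\le E(v,U)+C\mu([\partial U]_{21\lambda})$. Letting $\lambda\to0$ proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Assertion (i) is part of Proposition~\ref{prop:eps}. That proposition also shows that $\int_{Q_r(x)}e(u)\ge\varepsilon_*r^d$ for every $x\in\sing u$ and every small $r$. Since $e(u)\in L^1_{\loc}$ and $d<n$, the set of such points is $\Hs^d$-null \cite[\S2.4.3]{EG}. This proves (ii).

The convergence in (iii) is Proposition~\ref{prop:comp}. If $x_i\in\sing u_i$ and $x_i\to x\in\Omega$, then $\Phi(u,x,r)=\lim_i\Phi(u_i,x_i,r)\ge\varepsilon_0$ for all small $r$. Thus $u$ is not smooth near $x$.\qed

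\section{The singular set}

In the first two subsections, $u$ is a $k$-minimizer in a neighborhood of $\overline{B_1}$, and $E_1=1+E(u,B_1)$. We use only that $u$ is bounded and that $\mathcal Q_X(u)=0$.

\subsection{A logarithmic bound in every dimension}

\begin{lemma}\label{lem:log}
For $0<r\le1$ we have $r^{-d}E(u,B_r)\le C(E_1+|\log r|^{2k})$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. Put $s=|x|/r$ and $\theta(r)=r^{-d}\int\psi(s)|D^ku|^2$. With $X=\psi(s)x$, formula \eqref{Qweak} becomes
\[
0=r^{d+1}\theta'(r)+2k\int s\psi'(s)\Bigl|\frac{x}{|x|}\cdot\nabla D^{k-1}u\Bigr|^2+\mathcal R .
\]
The middle term is nonpositive. We estimate $\mathcal R$ using $|D^mX|\le Cr^{1-m}$, the Cauchy--Schwarz inequality and \eqref{interp}. For $r\le1/2$ this gives
\[
r\theta'(r)\ge-C\bigl(1+\theta(2r)\bigr)^{1-\frac1{2k}}.
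\]
Hence $M(r)=1+\sup_{[r,1]}\theta$ satisfies $M(r)\le CE_1+C|\log r|\,M(r)^{1-\frac1{2k}}$. Young's inequality gives $M(r)\le C(E_1+|\log r|^{2k})$, and the lemma follows.
\end{proof}

\subsection{Energy bounds on a cylinder}
If $Y$ is a spherical harmonic of degree $l$ and $x=e^t\omega$ with $\omega\in\mathbb S^{n-1}$, then
\begin{equation}\label{symbol}
(-\Delta)^k\bigl(g(t)Y(\omega)\bigr)=e^{-2kt}\bigl(P_l(\partial_t)g\bigr)Y,\qquad
P_l(z)=\prod_{j=0}^{k-1}(l+2j-z)(l+2j+d+z).
\end{equation}
This follows by iterating $-\Delta(|x|^zY)=(l-z)(l+z+n-2)|x|^{z-2}Y$. For $\xi>0$,
\begin{equation}\label{phase}
P_l(i\xi)=|P_l(i\xi)|\,e^{-i\beta_l(\xi)},\qquad
\beta_l(\xi)=\sum_{j=0}^{k-1}\int_{l+2j}^{l+2j+d}\frac{\xi\,ds}{s^2+\xi^2}.
\end{equation}
In particular, $0<\beta_l\le\beta_0=\alpha_{n,k}$.

\begin{prop}\label{prop:mono}
If $n\le n_k$, then
\[
\sup_{0<r\le1}r^{-d}E(u,B_r)+\int_{B_1}\frac{|x\cdot\nabla u|^2}{|x|^n}\,dx\le CE_1 .
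\]
\end{prop}

\begin{proof}
Expand $u(e^t\omega)=\sum_\gamma v_\gamma(t)Y_\gamma(\omega)$ in an orthonormal basis of real spherical harmonics, with $Y_\gamma$ of degree $l_\gamma$. Define
\[
h(t)=\sum_\gamma\sum_{m=1}^k(1+l_\gamma)^{2k-2m}|v_\gamma^{(m)}(t)|^2,\qquad
N(t)=\frac12\sum_\gamma P_{l_\gamma}(0)|v_\gamma(t)|^2 .
\]
We have $P_0(0)=0$, and $P_l(0)$ is comparable to $(1+l)^{2k}$ for $l\ge1$. The spectral description of $W^{k,2}((a,a+1)\times\mathbb S^{n-1})$, the boundedness of $u$ and \eqref{interp} therefore give, for $a\le-1$,
\begin{equation}\label{equiv}
c\,e^{-da}E(u,B_{e^{a+1}}\setminus B_{e^a})\le1+\int_a^{a+1}(h+N)\le C\bigl(1+e^{-da}E(u,B_{e^{a+1}})\bigr).
\end{equation}

Let $\chi\in C_c^\infty((-\infty,0))$ and $X=\chi(t)^2e^{-dt}x$. If $f$ is smooth, with coefficients $f_\gamma$ in the above expansion, then \eqref{Qsmooth} and \eqref{symbol} give
\[
\mathcal Q_X(f)=2\sum_\gamma\int\chi^2f_\gamma'\cdot P_{l_\gamma}(\partial_t)f_\gamma\,dt .
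\]
Apply Lemma~\ref{lem:1d} to each term. Both sides of the resulting inequality are continuous in $W^{k,2}$, so it extends to $u$. Since $\mathcal Q_X(u)=0$, we obtain
\begin{equation}\label{key}
\int(\chi^2)'N+c\int\chi^2h\le C\int\chi_*h,
\qquad
\chi_*=\Bigl(\sum_{m=1}^{2k}|\chi^{(m)}|\Bigr)\Bigl(\sum_{m=0}^{2k}|\chi^{(m)}|\Bigr).
\end{equation}

For $a\le-3$ and $0<\epsilon\le1$, let $\chi_a(t)=(1+e^{-\epsilon(t-a)})^{-1}$. This function is increasing and satisfies $(\chi_a)_*\le C\epsilon\chi_a^2$. Fix $\epsilon$, independently of $a$, so that the right-hand integrand of \eqref{key} for $\chi_a$ is at most $\frac c2\chi_a^2h$.

Use \eqref{key} with $\chi$ equal to $\chi_a$ times a cutoff with bounded derivatives, which equals $1$ on $[-T,-2]$ and vanishes outside $[-T-1,-1]$. By \eqref{equiv}, the interval $[-2,-1]$ contributes at most $CE_1$. By \eqref{equiv} and Lemma~\ref{lem:log}, the interval $[-T-1,-T]$ contributes at most $Ce^{-2\epsilon(T+a)}(E_1+T^{2k})$, which tends to $0$ as $T\to\infty$. Hence
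\[
\int_{-\infty}^{-2}\Bigl((\chi_a^2)'N+\frac c2\chi_a^2h\Bigr)\le CE_1 .
\]
We have $\chi_a\ge1/2$ on $[a,-2]$, and $(\chi_a^2)'$ is bounded below by a positive constant on $[a,a+1]$. Therefore
\[
\int_a^{a+1}N+\int_a^{-2}h\le CE_1\qquad\text{for all }a\le-3 .
\]
By \eqref{equiv}, summing over annuli bounds $r^{-d}E(u,B_r)$. Letting $a\to-\infty$ bounds the radial integral over $B_{e^{-2}}$, and \eqref{interp} bounds it over the rest of $B_1$.
\end{proof}

\subsection{Minimizing spirals}
The next proof uses the identity by which J\"ager and Kaul \cite{JK} studied the equator map. Here the Lagrange multiplier is negative, so no Hardy inequality is needed.

\begin{prop}\label{prop:spiral}
If $n>n_k$, there is $\xi>0$ such that $u(x)=|x|^{i\xi}\in\mathbb S^1\subset\mathbb S^m$ is a $k$-minimizer in $\R^n$ for every $m\ge1$.
\end{prop}

\begin{proof}
The function $\alpha_{n,k}$ is continuous, tends to $0$ at infinity, and takes a value at least $\pi$. Choose $\xi>0$ with $\alpha_{n,k}(\xi)=\pi$. By \eqref{phase}, $P_0(i\xi)=-\Lambda$ for some $\Lambda>0$.

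We have $|D^ju|\le C|x|^{-j}$ and $n>2k$. Hence $u\in W^{k,2}_{\loc}(\R^n)$, and by \eqref{symbol},
\[
(-\Delta)^ku=-\Lambda|x|^{-2k}u
\]
in the sense of distributions on $\R^n$; cutting off a ball of radius $s$ about the origin produces an error $O(s^d)$. By mollification, this equation can be tested with bounded, compactly supported $W^{k,2}$ maps.

Let $v\in W^{k,2}_{\loc}(\R^n,\mathbb S^m)$ agree with $u$ outside a compact set $K$. Since $2u\cdot(v-u)=-|v-u|^2$,
\[
E(v,K)-E(u,K)=\int|D^k(v-u)|^2+\Lambda\int\frac{|v-u|^2}{|x|^{2k}}\ge0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Assertion (iii) follows from Proposition~\ref{prop:spiral}, because $u(rx)=r^{i\xi}u(x)$. Assume now that $n\le n_k$.

By Proposition~\ref{prop:mono}, the maps $u(x_0+r\,\cdot)$ have locally bounded energy as $r\to0$. By Proposition~\ref{prop:comp}, every sequence $r_i\to0$ has a subsequence along which they converge to a $k$-minimizer in $\R^n$. The radial integral in Proposition~\ref{prop:mono} is finite and scale invariant, so the limit is homogeneous of degree $0$. This proves (i).

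For (ii) we use Federer's dimension reduction, as in \cite[Section~5]{SU}. Suppose that $\Hs^s(\sing u)>0$ for some $s>d-1$. At $\Hs^s$-a.e.\ $x_0\in\sing u$, we have
\[
\limsup_{r\to0}r^{-s}\Hs^s_\infty(\sing u\cap B_r(x_0))>0
\]
by \cite[2.10.19]{Fe}. Take a tangent map along radii realizing this upper limit. By Theorem~\ref{thm1}~(iii), its singular set has positive $\Hs^s$ measure.

Now let $v$ be a homogeneous $k$-minimizer in $\R^n$ with $\Hs^s(\sing v)>0$, invariant under translations along a subspace $L$ with $\dim L<s$. Repeat the previous step for $v$ at a point $x_0\notin L$. Since $x\cdot\nabla v=0$, the new tangent map is invariant along $L\oplus\R x_0$.

After finitely many steps we reach such a map with $\dim L\ge s$, hence $\dim L\ge d$. Its singular set is a nonempty closed cone invariant along $L$, so it contains $L$. This contradicts Theorem~\ref{thm1}~(ii).

Finally, let $d=1$ and suppose that singular points $x_i\ne x_0$ converge to $x_0\in\Omega$. A tangent map along $r_i=|x_i-x_0|$ is singular at a unit vector, hence along a ray. This again contradicts Theorem~\ref{thm1}~(ii).\qed

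\section{Targets with finite fundamental group}

In this section $\N$ satisfies the assumptions of Theorem~\ref{thm3}. Its universal covering $\pi:\widetilde\N\to\N$ is then compact and $(2k-1)$-connected.

\subsection{Comparison through the universal covering}

\begin{lemma}\label{lem:sub}
For each $\gamma>0$ there is $C_\gamma$ such that every $k$-minimizer $u$ in a neighborhood of $\overline{Q_r(x)}$ satisfies
\[
E(u,Q_{r/2}(x))\le\gamma E(u,Q_r(x))+C_\gamma r^d .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: singular retractions.} This is a smooth version of \cite[Lemma~6.1]{HL}. Embed $\widetilde\N$ in $\R^{\nu'}$ with $\nu'>2k$. Dilate it so that the nearest point retraction is smooth on $[\widetilde\N]_{10}$, and let $Y$ be a closed cube with integer vertices containing this set.

Let $L$ be the union of $K_{2k}\cap Y$ and of the unit grid cubes that meet $[\widetilde\N]_5$. Since $\widetilde\N$ is $(2k-1)$-connected, the retraction extends continuously from these cubes to $L$. By approximation, there is a smooth map $F$ from a neighborhood of $L$ into $\widetilde\N$ which is the identity on $\widetilde\N$.

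Take $\Psi$ and $\rho$ from Lemma~\ref{lem:collapse} in $\R^{\nu'}$, with $S=X_{2k+1}$. Let $\zeta$ be a cutoff equal to $0$ on $[\widetilde\N]_1$ and to $1$ outside $[\widetilde\N]_2$, and put $\Theta(y)=y+\zeta(y)(\Psi(y)-y)$. For $b$ in a fixed small ball, the map
\[
R_b(y)=F(b+\Theta(y-b))
\]
is defined and smooth near the convex hull of $\widetilde\N$, off $b+S$. It fixes the points of $\widetilde\N$ and satisfies $|D^jR_b(y)|\le C\rho(y-b)^{-j}$.

\emph{Step 2: lifting.} Take $x=0$ and $r=1$. By Theorem~\ref{thm1}, $\Hs^{n-2}(\sing u)=0$. Almost every translate of a Lipschitz disk therefore misses $\sing u$, so $Q_1\setminus\sing u$ is connected and simply connected. On this set $u=\pi\circ\tilde u$, where $\tilde u$ is smooth and bounded and $e(\tilde u)\le Ce(u)$.

\emph{Step 3: comparison.} Divide $Q_{3/4}\setminus Q_{1/2}$ into $M$ cubical shells of equal width. One of them, say $A$, satisfies $\int_Ae(u)\le M^{-1}\int_{Q_1}e(u)$. Let $\chi$ be a smooth cutoff equal to $1$ on the cube enclosed by $A$ and to $0$ beyond $A$. Fix $p\in\widetilde\N$ and put $f=(1-\chi)\tilde u+\chi p$. Young's inequality gives $e(f)\le Ce(u)+C_M$.

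For a.e.\ $b$, Sard's theorem shows that $\sing u\cup f^{-1}(b+S)$ is $\Hs^{n-1}$-null; this set is relatively closed in $Q_1$. Off it, $w_b=\pi\circ R_b\circ f$ is smooth and $e(w_b)\le C\rho(f-b)^{-2k}e(f)$. Averaging over $b$ gives a competitor $w_b\in W^{k,2}(Q_1,\N)$ with $E(w_b,A)\le C\int_Ae(f)$. It is constant on the cube enclosed by $A$ and equal to $u$ beyond $A$. By minimality, \eqref{GN} and \eqref{interp},
\[
E(u,Q_{1/2})\le\frac CM\int_{Q_1}e(u)+C_M\le\frac CM E(u,Q_1)+C_M .
\]
It remains to take $M$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
For (i) we may assume that $Q_2\Subset\Omega$ and estimate $E(u,Q_1)$. Let $\sigma<\infty$ be the supremum of $E(u,Q_r(x))$ over all cubes with $Q_{2r}(x)\subset Q_2$. Each such cube splits into $4^n$ cubes $Q_{r/4}(y)$ with $Q_r(y)\subset Q_2$. Lemma~\ref{lem:sub} with $\gamma=4^{-n}/2$ gives $\sigma\le\sigma/2+C$. Hence $E(u,Q_1)\le2C$.

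By (i) and Theorem~\ref{thm1}~(iii), the set $\mathcal M$ of all $k$-minimizers in $Q_2$ is compact in $W^{k,2}_{\loc}(Q_2)$. For $u\in\mathcal M$, Theorem~\ref{thm1}~(ii) provides a finite cover of $\sing u\cap\overline{Q_1}$ by cubes $Q_{r_i}(x_i)$ with $x_i\in\overline{Q_1}$, $r_i\le1/2$ and $\sum_ir_i^d\le1/4$. By Theorem~\ref{thm1}~(iii), the same cover serves for all elements of $\mathcal M$ near $u$.

Finitely many covers therefore serve for all of $\mathcal M$, and there is $\delta\in(0,1)$ such that $\sum_ir_i^{d-\delta}\le1/2$ for each of them. Rescale each cube $Q_{r_i}(x_i)$ to $Q_1$ and iterate. We obtain $\Hs^{d-\delta}(\sing u\cap\overline{Q_1})=0$, which proves (ii).\qed

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem:nk}
For $2k<n\le n_k$ we have $\sup_{\xi>0}\alpha_{n,k}(\xi)<\pi$. Moreover, $n_1=n_2=\infty$, $n_3=30$, and $2k+4\le n_k<\infty$ for $k\ge3$.
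\end{lemma}

\begin{proof}
The function $\alpha_{n,k}$ increases with $n$. It tends to $\pi/2$ as $\xi\to0$ and to $0$ as $\xi\to\infty$. This proves the first statement.

The integrand in \eqref{alpha} is positive and has integral $\pi/2$ over $(0,\infty)$. If $k\le2$ or $n-2k\le4$, each point belongs to at most two of the intervals $(2j,2j+n-2k)$, so $\alpha_{n,k}<\pi$. If we let $n\to\infty$ and then $\xi\to\infty$, then $\alpha_{n,k}(\xi)$ tends to $k\pi/2$. Hence $n_k<\infty$ for $k\ge3$.

For $k=3$ we have $0<\alpha_{n,3}<3\pi/2$. By \eqref{phase}, $\alpha_{n,3}(\xi)<\pi$ if and only if the quantity
\[
-\frac{\operatorname{Im}P_0(i\xi)}{\xi}=(n-6)\bigl(3\xi^4-(n^2-24n+68)\xi^2+8(n-2)(n-4)\bigr)
\]
is positive. For $n=30$ the last factor is $3\xi^4-248\xi^2+5824$, which has no real root. For $n=31$ it is $3\xi^4-285\xi^2+6264$, which has positive roots.
\end{proof}

\begin{lemma}\label{lem:1d}
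Let $2k<n\le n_k$, $l\ge0$, $g\in C^\infty(\R)$ and $\chi\in C_c^\infty(\R)$. Put $h_g=\sum_{m=1}^k(1+l)^{2k-2m}|g^{(m)}|^2$, and define $\chi_*$ as in \eqref{key}. Then, with constants independent of $l$,
\[
-\int\chi^2g'\,P_l(\partial_t)g\ge\frac{P_l(0)}2\int(\chi^2)'g^2+c\int\chi^2h_g-C\int\chi_*h_g .
\]
\end{lemma}

\begin{proof}
Write $\Lambda=1+l$, $y=g'$ and $P_l(z)=P_l(0)+zR(z)$. Then $R(z)=\sum_{m=0}^{2k-1}r_mz^m$ with $|r_m|\le C\Lambda^{2k-1-m}$. An integration by parts gives
\[
-\int\chi^2g'\,P_l(\partial_t)g=\frac{P_l(0)}2\int(\chi^2)'g^2-\int\chi^2y\,R(\partial_t)y .
\]

We first claim that
\begin{equation}\label{pos}
-\operatorname{Re}R(i\xi)\ge c(\Lambda^2+\xi^2)^{k-1}\qquad\text{for all }\xi\in\R .
\end{equation}
By evenness and continuity we may take $\xi>0$. By \eqref{phase}, the left-hand side equals $|P_l(i\xi)|\sin\beta_l(\xi)/\xi$. By Lemma~\ref{lem:nk}, $\sin\beta_l\ge c\beta_l$. If $l\ge1$ or $\xi\ge1$, then $|P_l(i\xi)|\ge c(\Lambda^2+\xi^2)^k$ and $\beta_l(\xi)\ge c\xi/(\Lambda^2+\xi^2)$. If $l=0$ and $\xi\le1$, then $|P_0(i\xi)|\ge c\xi$ and $\beta_0(\xi)\ge\pi/4$. This proves \eqref{pos}.

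By Plancherel's theorem and the Leibniz rule,
\[
-\int\chi y\,R(\partial_t)(\chi y)\ge c\sum_{m=0}^{k-1}\Lambda^{2k-2-2m}\int|(\chi y)^{(m)}|^2\ge c\int\chi^2h_g-C\int\chi_*h_g .
\]

It remains to compare $\int\chi y\,R(\partial_t)(\chi y)$ with $\int\chi^2y\,R(\partial_t)y$. Their difference is a linear combination of the terms $r_m\int\chi\chi^{(a)}y\,y^{(m-a)}$ with $1\le a\le m\le2k-1$. After at most $k-1$ integrations by parts, each of them is a combination of terms
\[
r_m\int\chi^{(a')}\chi^{(b')}y^{(p)}y^{(q)},\qquad
1\le a'\le2k,\quad 0\le b'\le2k,\quad p,q\le k-1,\quad p+q\le m-1 .
\]
Since $|r_m|\le C\Lambda^{k-1-p}\Lambda^{k-1-q}$, each such term is bounded by $C\int\chi_*h_g$.
\end{proof}

\end{document}
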